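# The derived Riemann–Hilbert correspondence for Stokes data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the irregular Riemann–Hilbert correspondence is an equivalence of derived analytic moduli stacks, between algebraic flat bundles with prescribed good irregular values and the Stokes data of Porta and Teyssier. The result holds in any dimension and allows ramification and perfect complexes. The only condition imposed on a family concerns the irregular values of its members. We also construct an algebraic stack of lattices whose non-resonant parts form an analytic open cover of the stack of Stokes filtered local systems. As an application, Stokes data with quasi-unipotent formal monodromy are Zariski dense.

**Contents**

1. Introduction
2. The two moduli problems
3. Good lattices
4. Asymptotic analysis with parameters
5. The de Rham and the Betti embeddings
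6. The Riemann–Hilbert correspondence
7. Formal monodromy

## 1. Introduction

The monodromy of a linear differential equation depends holomorphically on the coefficients of the equation. On a smooth projective variety, Simpson [Sim] turned this fact into an analytic isomorphism between two algebraic moduli spaces, that of flat bundles and that of local systems. Porta [Por] extended it to derived stacks of perfect complexes. The isomorphism is transcendental, and many of its uses come from playing the two algebraic structures against each other.

On an open variety, a flat bundle may have irregular singularities, and its monodromy has to be supplemented by Stokes data. For curves, the resulting moduli are compared in [BV, Boa, IS]. In higher dimension, Kedlaya [Ked] and Mochizuki [Mo1] showed that every flat bundle acquires a good formal structure after blowing up at infinity. Mochizuki [Mo2] and Sabbah [Sab] showed that individual good flat bundles correspond to Stokes filtered local systems. Porta and Teyssier [PT] then proved that Stokes data form a locally geometric derived stack.

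On the de Rham side, Pantev and Toën [PaT] studied the derived moduli functor, and Mochizuki [Mo4] recently proved that flat bundles of bounded rank and irregularity form a bounded family. Comparisons in families are known for regular singularities [NS, FMS, BBT] and for good lattices over a smooth parameter space [Mo1, Chapters 3–4]. To our knowledge, the two moduli problems have not been identified in the irregular case beyond dimension one.

There are three obstacles to doing so.

1. Flat bundles on an open variety do not form an Artin stack. On $\mathbb G_m$, the automorphism group of $d+\operatorname{diag}(0,\lambda)\,dx/x$ jumps in dimension exactly when $\lambda\in\mathbb Z$.
2. Asymptotic analysis starts from a lattice at infinity. A family does not come with one, and it is not clear that the lattices of its members fit together.
3. The moduli are singular. In dimension at least two, the integrability condition prevents one from extending a family over a singular base to a smooth ambient space.

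We overcome them in the following setting.

**Situation 1.1.** Let $X$ be a smooth connected complex projective variety, $D=D_1\cup\dots\cup D_l$ a strict normal crossing divisor, and $U=X\setminus D$. Let $\pi\colon\widetilde X\to X$ be the real blow-up along the components of $D$. Let $\mathscr I$ be a good sheaf of possibly ramified irregular values [PT, §10].

Let $\mathbf{St}_{\mathscr I}$ be the derived stack of Stokes functors with perfect values. Let $\mathbf{St}^{\mathrm{flat}}_{\mathscr I}$ be its open substack of Stokes filtered local systems. Let $\mathbf{Conn}$ be the derived prestack of perfect complexes with flat connection on $U$. We denote by
$$\mathbf{Conn}^{\mathrm{an}}_{\mathscr I}\subset\mathbf{Conn}^{\mathrm{an}}$$
the full substack of those families in which the cohomology bundles of every member have good formal structure with irregular values in $\mathscr I$. Our main result is the following.

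**Theorem 1.2** (Theorem 6.3.2). *In Situation 1.1, there is a canonical equivalence of derived analytic stacks*
$$\mathrm{RH}\colon\ \mathbf{Conn}^{\mathrm{an}}_{\mathscr I}\ \xrightarrow{\ \sim\ }\ \mathbf{St}_{\mathscr I}^{\mathrm{an}}.$$
*It identifies families of flat bundles with families of Stokes filtered local systems. On points, it is the correspondence of Mochizuki and Sabbah.*

The statement involves no lattice, no stability condition and no restriction on exponents. It shows that the de Rham functor becomes geometric after analytification, and that it then has an algebraic model over $\mathbb Z$. By the theorem of Kedlaya and Mochizuki, every algebraic flat bundle on a smooth quasi-projective variety is a point of one of these stacks.

The algebraic structure of the de Rham side is recovered by choosing lattices. A *window* is a tuple $\Xi=(\Xi_1,\dots,\Xi_l)$ of open subsets of $\mathbb C$ on each of which $\mathbf e(\lambda)=\exp(-2\pi i\lambda)$ is injective.

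**Theorem 1.3** (Proposition 3.1.2 and Theorem 6.2.2). *Good lattices with irregular values in $\mathscr I$ form an Artin stack $\mathbf{Lat}_{\mathscr I}$ locally of finite type over $\mathbb C$. For every window $\Xi$, the map $\mathrm{RH}$ is an open immersion from the analytic stack of good lattices with exponents in $\Xi$ to the classical truncation of $(\mathbf{St}^{\mathrm{flat}}_{\mathscr I})^{\mathrm{an}}$. These open immersions cover the target.*

This constrains the geometry of Stokes data. A Stokes filtered local system has a formal monodromy $T_\nu$ around each $D_\nu$.

**Theorem 1.4** (Theorem 7.2.1). *Let $Z$ be an irreducible component of the stack of Stokes filtered local systems of rank $r$. The Zariski closure in $(\mathbb C^\times)^{rl}$ of the tuples of eigenvalues of $(T_1,\dots,T_l)$ on $Z$ is a finite union of torsion translates of subtori. The points where all the $T_\nu$ are quasi-unipotent are Zariski dense in $Z$.*

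For $\mathscr I=0$, the density is a theorem of Esnault and Kerz [EK]. Their proof uses the Galois action on the étale fundamental group, a tool which is not available for Stokes data. We follow instead the transcendental method used for local systems in [BW, BBT], which goes back to Brieskorn and Simpson. Theorem 1.3 is what makes it applicable.

To prove Theorem 1.2, we embed both moduli problems into modules over differential operators with moderate growth coefficients on $\widetilde X$. It then suffices to show that the two images coincide, and this can be done by dévissage. There are three ingredients.

The first is Theorem 3.3.1: over a smooth base, a family whose members have irregular values in $\mathscr I$ automatically has a good lattice. The second is the theorem of Porta and Teyssier that Stokes functors are closed under limits and colimits. It allows us to modify the base, push forward, and induct on supports. A similar use of modifications of the parameter space occurs in [FMS]. The third is the stack $\mathbf{Lat}_{\mathscr I}$, which reduces the construction of a family with prescribed Stokes data to the implicit function theorem.

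**Linear overview.** In §2 we set up the two moduli problems and state the results that we import. In §3 we study good lattices. The analysis is in §4; it is of a classical kind, and we prove it in the form that we need. The two embeddings are constructed in §5. Theorems 1.2 and 1.3 are proved in §6, and Theorem 1.4 in §7.

**Notation 1.5.** We remain in Situation 1.1 throughout. Gradings are cohomological. Connections in families are relative to the base. Categories of modules and tensor products are derived, except in §3 and where we say otherwise.

## 2. The two moduli problems

### 2.1. Irregular values

**Recollection 2.1.1** ([PT, §10]). Fix $d\ge1$ such that $\mathscr I$ becomes unramified after extracting $d$-th roots. Let $\mathcal X\to X$ be the root stack of order $d$ along each $D_\nu$. It is smooth and proper, it contains $U$, and its real blow-up is $\widetilde X$. We keep the letters $D,D_\nu$ for the reduced preimages in $\mathcal X$. *Adapted coordinates* are coordinates $(z_1,\dots,z_q,y)$ on a chart of $\mathcal X$, centred at the point under consideration, with $D=\{z_1\cdots z_q=0\}$.

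The sheaf $\mathscr I$ comes from a subsheaf of $\mathcal O(*D)/\mathcal O$ on $\mathcal X^{\mathrm{an}}$. Its stalks are finite, and each stalk generates the sheaf nearby. Goodness implies that the difference of two distinct germs has the form $uz^{-m}$, with $u$ a unit and $0\neq m\in\mathbb N^q$. It also implies that the vectors $m$ occurring at a given point are totally ordered. For $\theta\in\widetilde X$, the order on $\mathscr I_\theta$ is defined by $a\le b$ if $e^{a-b}$ has moderate growth near $\theta$.

We use the same letter for a section of $\mathscr I$ and for a local lift of it to $\mathcal O(*D)$.

**Lemma 2.1.2.** *Étale locally on $\mathcal X$, the sheaf $\mathscr I$ is generated by finitely many algebraic sections of $\mathcal O(*D)/\mathcal O$.*

*Proof.* Choose $c$ with $\mathscr I\subset\mathcal O(cD)/\mathcal O$. Let $\mathscr I_\nu$ be the image of $\mathscr I$ in $\mathcal N_\nu=\mathcal O(cD)/\mathcal O(cD-cD_\nu)$. Two germs with difference $uz^{-m}$ agree in $\mathcal N_\nu$ exactly when $z^{-m}$ has no pole along $D_\nu$. Hence $\mathscr I_\nu$ is locally constant on $D_\nu$.

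It therefore defines a finite étale cover of the thickened divisor $cD_\nu$, with a tautological section of the pullback of $\mathcal N_\nu$. Both are algebraic by GAGA for proper stacks [PY]. The map $\mathcal O(cD)/\mathcal O\to\bigoplus_\nu\mathcal N_\nu$ is injective, and the analytic local ring at a point $x$ is faithfully flat over the strictly henselian one. So every element of $\mathscr I_x$ is algebraic.

Choose an étale neighbourhood of $x$ on which these elements are defined and in which every stratum is connected and has $x$ in its closure. Along a stratum, $\mathscr I$ is locally constant and sections of $\mathcal O(*D)/\mathcal O$ satisfy the identity principle [PT, §10.2]. Thus $\mathscr I_x$ generates $\mathscr I$ on this neighbourhood. ∎

### 2.2. Flat bundles

**Definition 2.2.1.** Let $\widehat{\mathcal O}_x$ be the completed local ring of a chart of $\mathcal X$ at a point $x$. A finite free $\widehat{\mathcal O}_x$-module with a meromorphic flat connection is *formally split* if it is a direct sum $\bigoplus_{a\in\mathscr I_x}\Lambda_a$ such that $\nabla+da$ is a logarithmic connection on $\Lambda_a$. A flat bundle $E$ on $U$ is *of type $\mathscr I$* if $E\otimes\widehat{\mathcal O}_x(*D)$ has a formally split lattice for every $x$.

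Formal connections attached to distinct values $a$ have no non-zero morphisms or extensions between them. Regular connections are closed under subquotients and extensions. Hence so are flat bundles of type $\mathscr I$.

**Recollection 2.2.2.** We use two results about individual flat bundles.

1. A flat bundle of type $\mathscr I$ extends to a vector bundle on $\mathcal X$ which is formally split at every point ([Ked, Theorem 5.3.4], [Mo1, §2.7]).
2. Attach to such a bundle its local system of horizontal sections $v$, filtered by the conditions that $e^{-a}v$ has moderate growth. This is an equivalence onto Stokes filtered local systems indexed by $\mathscr I$ ([Mo2], [Sab, Chapter 12]). In the language of [PT], these are the Stokes functors with values in finite dimensional vector spaces.

For a connective commutative dg algebra $A$, let $\mathrm{DMod}(A)$ be the $\infty$-category of quasi-coherent $\mathcal D_U\otimes A$-modules. We define $\mathbf{Conn}(A)$ to be the $\infty$-groupoid of its objects which are perfect over $\mathcal O_U\otimes A$.

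### 2.3. Stokes functors

**Recollection 2.3.1** ([PT, §§2.5, 4, 5]). Fix a subanalytic stratification of $\widetilde X$ for which the sheaf of posets $\mathscr I$ is constructible. Call an open set $W$ *small* if its category of exit paths has an initial object $\theta$. Small open sets form a basis of the topology. The sections of a constructible hypersheaf over $W$ are its stalk at $\theta$; in particular $\mathscr I(W)=\mathscr I_\theta$.

For $a\in\mathscr I_\theta$ and $V\in\mathrm{Mod}_A$, let $h_a\otimes V\colon\mathscr I_\theta\to\mathrm{Mod}_A$ be the functor equal to $V$ at the elements $b\ge a$ and to $0$ elsewhere. The $\infty$-category $\mathrm{St}(A)$ of Stokes functors is the category of global sections of a hypersheaf on $\widetilde X$. Its value on a small $W$ is the full subcategory of $\mathrm{Fun}(\mathscr I_\theta,\mathrm{Mod}_A)$ spanned by the functors
$$\bigoplus_{a\in\mathscr I_\theta}h_a\otimes V_a .$$
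Restriction is given by left Kan extension. Globally, $\mathrm{St}(A)$ is a full subcategory of $\mathrm{Fun}(\mathcal I,\mathrm{Mod}_A)$, where $\mathcal I$ is the total category of $\mathscr I$ over the exit paths. We use two theorems.

1. $\mathrm{St}(A)$ is closed under limits and colimits in $\mathrm{Fun}(\mathcal I,\mathrm{Mod}_A)$ [PT, Theorem 1.7].
2. Stokes functors with perfect values form a derived stack $\mathbf{St}_{\mathscr I}$ which is locally geometric and locally of finite presentation over $\mathbb Z$. Those with projective values form an open $1$-Artin substack $\mathbf{St}^{\mathrm{flat}}_{\mathscr I}$ [PT, Theorems 1.6 and 1.11].

**Lemma 2.3.2.** *Objectwise truncation defines a $t$-structure on $\mathrm{St}(A)$. For a morphism $P\to A$, the category $\mathrm{St}(A)$ is the category of $A$-modules in $\mathrm{St}(P)$.*

*Proof.* Over a small open set, all values of a Stokes functor are finite direct sums of the $V_a$. Applying an additive functor objectwise therefore gives another Stokes functor. This covers truncation and restriction of scalars.

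Conversely, suppose that an $A$-linear functor $F$ is Stokes over $P$. It is the colimit of its bar resolution, whose terms $F\otimes_PA^{\otimes n}$, $n\geq 1$, are Stokes over $A$. So $F$ is Stokes over $A$ by Recollection 2.3.1(1). ∎

### 2.4. Analytification

We use the differential graded model of derived analytic geometry; see [Pri] for its comparison with Lurie's. A *dg space* $S$ is a complex space $S^0$ with a sheaf $\mathcal O_S$ of commutative dg algebras in degrees $\le0$, coherent in each degree and equal to $\mathcal O_{S^0}$ in degree $0$. Its truncation $t_0S$ is the subspace with structure sheaf $H^0(\mathcal O_S)$. Derived analytic stacks are functors on dg spaces which satisfy descent and invert quasi-isomorphisms.

**Definition 2.4.1.** For a derived prestack $\mathbf Y$ over $\mathbb C$, let $\mathbf Y^{\mathrm{an}}(S)$ be the global sections of the sheaf on $S^0$ associated with $V\mapsto\mathbf Y(\Gamma(V,\mathcal O_S))$, for $V$ Stein. We let $\mathbf{Conn}^{\mathrm{an}}_{\mathscr I}(S)\subset\mathbf{Conn}^{\mathrm{an}}(S)$ consist of the families whose fibre at every point of $t_0S$ has cohomology bundles of type $\mathscr I$.

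For locally geometric stacks locally of finite presentation, $\mathbf Y^{\mathrm{an}}$ is the usual analytification; compare [HP].

## 3. Good lattices

### 3.1. The stack of good lattices

**Definition 3.1.1.** A *good lattice* over a $\mathbb C$-scheme $T$ is a vector bundle $\Lambda$ on $\mathcal X\times T$ with a flat connection with poles along $D\times T$, subject to the following condition. Étale locally, there is a basis of $\Lambda$ in which the connection matrix is
$$-dQ+B,\qquad Q=\operatorname{diag}(a_1,\dots,a_r),\quad a_i\in\mathscr I,$$
with $B$ logarithmic. We call such a basis *good*. We write $\mathbf{Lat}_{\mathscr I}$ for the stack of good lattices.

A change of basis $g$ turns $-dQ+B$ into $-dQ'+B'$, where
$$B'=g^{-1}Bg+g^{-1}dg+g^{-1}(g\,dQ'-dQ\,g). \tag{3.1}$$
Let $\Pi_{ab}$ be the polar divisor of $a-b$. The logarithmic form $z^m\,d(uz^{-m})$ does not vanish anywhere on $\{z^m=0\}$. Hence $B'$ is logarithmic if and only if
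$$g_{ij}\in\mathcal O(-\Pi_{a_ia'_j})\quad\text{for all } i,j. \tag{3.2}$$

**Proposition 3.1.2.** *The stack $\mathbf{Lat}_{\mathscr I}$ is algebraic and locally of finite type over $\mathbb C$, with affine diagonal.*

*Proof.* Define a stack $\mathcal V$ over $\mathcal X$ as follows. Its objects are, étale locally, tuples $(a_i)$ of sections of $\mathscr I$. An isomorphism $(a'_j)\to(a_i)$ is an invertible matrix whose entries are sections of the pullbacks of the line bundles $\mathcal O(-\Pi_{a_ia'_j})$. Composition makes sense because $\Pi_{ac}\le\Pi_{ab}+\Pi_{bc}$.

By Lemma 2.1.2, $\mathcal V$ is covered by étale charts of $\mathcal X$. Between two such charts, the sheaf of isomorphisms is an open subset of a vector bundle, defined by the non-vanishing of determinants. It is thus smooth and affine over the base. So $\mathcal V$ is an algebraic stack, smooth over $\mathcal X$, with affine diagonal.

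By [HR, Theorem 1.3], the Weil restriction of such a stack along a proper flat morphism is algebraic, locally of finite presentation, with affine diagonal. Let $\mathcal W$ be the Weil restriction of $\mathcal V$ along $\mathcal X\to\operatorname{Spec}\mathbb C$.

A $T$-point of $\mathcal W$ is a vector bundle $\Lambda$ on $\mathcal X\times T$ with an atlas of labelled bases related as in (3.2). By (3.1), the connections for which these bases are good form a torsor under $\Omega^1(\log D)\otimes\mathcal{E}nd(\Lambda)$. The global sections of this torsor are represented by an affine scheme of finite presentation over $T$, in which flatness is a closed condition. By (3.2), a good lattice determines its maximal atlas. Hence $\mathbf{Lat}_{\mathscr I}$ is affine and of finite presentation over $\mathcal W$. ∎

### 3.2. Exponents

**Construction 3.2.1.** Take a good basis near $D_\nu$. Put two indices $i,j$ in the same block if $a_i-a_j$ has no pole along $D_\nu$. The *residue* of $\Lambda$ along $D_\nu$ is the block diagonal part of $\operatorname{Res}_{D_\nu}B$.

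This is a well defined endomorphism of $\Lambda|_{D_\nu\times T}$. Indeed, (3.2) shows that $g|_{D_\nu}$ is block diagonal and that the diagonal blocks of $\operatorname{Res}_{D_\nu}(g\,dQ'-dQ\,g)$ vanish. Since $D_\nu$ is proper, connected and reduced, the characteristic polynomial of the residue has its coefficients in $\mathcal O(T)$. Its roots are the *exponents* of $\Lambda$ along $D_\nu$.

We compare lattices at the generic points of $D$. Let $k$ be a field of characteristic zero and put $\partial=z\,d/dz$. A $k[[z]]$-lattice $N$ in a differential module over $k((z))$ is *split* if $N=\bigoplus_aN_a$, where $a\in z^{-1}k[z^{-1}]$ and $N_a$ is stable under $\partial+\partial a$. Its exponents are the eigenvalues of $\partial+\partial a$ on the spaces $N_a/zN_a$.

The completion of a good lattice over a field at the generic point of $D_\nu$ is split, with the same exponents. This is the splitting lemma [Lev]: it removes the off-diagonal blocks of $B$ level by level, without changing the diagonal blocks modulo $z$.

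**Lemma 3.2.2.** *Let $N,N'$ be split lattices and let $f\colon N[1/z]\to N'[1/z]$ be a non-zero horizontal map. The least $j\in\mathbb Z$ with $f(N)\subset z^{-j}N'$ has the form $\lambda'-\lambda$, for exponents $\lambda$ of $N$ and $\lambda'$ of $N'$.*

*Proof.* The map $f$ respects the decompositions. For some $a$, it induces a non-zero map $N_a/zN_a\to z^{-j}N'_a/z^{-j+1}N'_a$ commuting with $\partial+\partial a$. The two sides therefore have a common eigenvalue. ∎

For a window $\Xi$, the subscript $\Xi$ will mean that the exponents along $D_\nu$ lie in $\Xi_\nu$, for every $\nu$.

**Proposition 3.2.3.** *Let $A$ be a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$.*

1. *Restriction to $U$ is fully faithful on $\mathbf{Lat}_{\mathscr I,\Xi}(A)$.*
2. *Let $E$ be a flat bundle on $U\times\operatorname{Spec}A$ whose closed fibre is of type $\mathscr I$. Suppose that the exponents of that fibre along $D_\nu$ lie in $\Xi_\nu+\mathbb Z$. Then $E$ extends to an object of $\mathbf{Lat}_{\mathscr I,\Xi}(A)$.*

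*Proof.* (1) Forget the action of $A$. By Lemma 3.2.2, a horizontal map between two such lattices has no pole at the generic points of $D$. It therefore has no pole at all.

(2) We begin with a remark. For a vector bundle $\Lambda$ with a meromorphic connection, put
$$\Lambda(a)=\{v\in\Lambda:(\nabla+da)v\in\Omega^1(\log D)\otimes\Lambda\}.$$
This is the kernel of an $\mathcal O$-linear map, so its formation commutes with completion. By Nakayama's lemma, $\Lambda$ is good if and only if it is locally the sum of the $\Lambda(a)$. In particular, a lattice which is formally split everywhere is good.

Viewed over $\mathbb C$, the bundle $E$ is an iterated extension of its closed fibre. It is thus of type $\mathscr I$, with the same exponents modulo $\mathbb Z$. Let $\Lambda$ be a formally split lattice given by Recollection 2.2.2(1).

Twisting by $\mathcal O(D_\nu)$ lowers all exponents along $D_\nu$ by $1$. On the other hand, consider the kernel of the projection of $\Lambda$ to the generalized $\lambda$-eigenbundle of the residue on $D_\nu$. It is again formally split, and it has the same exponents except that $\lambda$ becomes $\lambda+1$. After finitely many such operations, the exponents of $\Lambda$ lie in $\Xi$. By the argument of (1), $A$ then preserves $\Lambda$.

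A formal logarithmic connection with exponents in $\Xi$ is functorially of the form $\widehat{\mathcal O}_x\otimes_{\mathbb C}V$, with constant connection matrices on $V$. Applying this to each block gives an $A$-linear isomorphism $\widehat\Lambda_x\simeq\widehat{\mathcal O}_x\otimes_{\mathbb C}V$. This module becomes $A$-flat after inverting the equation of $D$, so $V$ is free over $A$. Hence $\Lambda$ is a vector bundle on $\mathcal X\times\operatorname{Spec}A$. It is good by the initial remark. ∎

### 3.3. Existence of lattices in families

**Theorem 3.3.1.** *Let $M$ be a polydisc and let $E$ be a flat bundle on $U\times\operatorname{Spec}\mathcal O(M)$ whose fibre at every point of $M$ is of type $\mathscr I$. For every $s\in M$, the bundle $E$ extends to a good lattice over $R=\mathcal O_{M,s}$.*

*Proof.* Let $\mathfrak m$ be the maximal ideal of $R$, and put $R_n=R/\mathfrak m^n$. Choose a window suited to $E_s$. Proposition 3.2.3 gives compatible good lattices $\Lambda_n$ in $E\otimes R_n$. By Proposition 3.1.2, they come from a good lattice $\widehat\Lambda$ over the completion $\widehat R$.

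Embed $E$ as a subbundle of $\mathcal O(j)^p$ on $U\times\operatorname{Spec}R$, for an ample $\mathcal O(1)$ on $X$. We claim that the resulting maps
$$\psi_n\colon\Lambda_n\to\mathcal O(j)^p(*D)$$
have poles of order bounded independently of $n$.

*Step 1: the generic fibre.* The triple $(X,D,\mathscr I)$ is defined over a countable field $k_0\subset\mathbb C$, and $E$ is defined over a finitely generated $k_0$-algebra $R_0\subset\mathcal O(M)$. Evaluation at a very general point $s'\in M$ is injective on $R_0$.

Choose a field $\Omega_0\supset R$ and an embedding $\mathbb C\to\Omega_0$ whose composite with this evaluation is the inclusion of $R_0$. Transporting a good lattice of $E_{s'}$ along the embedding, we find that $E\otimes_R\Omega_0$ has a good lattice.

*Step 2: a coherent split lattice.* It is enough to prove the claim at the generic point of a component of $D$ in a chart. Write the completed local ring there as $k[[z]]$, with $\partial k=0$. Put $R'=R\otimes_{\mathbb C}k$. This ring is Noetherian and is contained in $\Omega=\operatorname{Frac}(\Omega_0\otimes_{\mathbb C}k)$. Put $\mathbb E=E\otimes R'((z))$.

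By Step 1, $\mathbb E\otimes\Omega((z))$ has a split lattice $L=\bigoplus_aL_a$. The indices $a$ are germs of $\mathscr I$, so their coefficients lie in $k$. Put
$$N=\mathbb E\cap L .$$
For some $c$ we have $L\subset z^{-c}\Omega[[z]]^p$, and hence $N\subset z^{-c}R'[[z]]^p$. Thus $N$ is finite over $R'[[z]]$ and $z$-adically complete. Moreover $N[1/z]=\mathbb E$ and $N\cap z^iL=z^iN$.

We show that $N$ is the direct sum of the $N_a=N\cap L_a$. Suppose that there are at least two indices. Fix one of them, $a_0$, and let $m$ be the largest pole order of the $a-a_0$. The operator
$$\delta=z^m(\partial+\partial a_0)$$
preserves $L$ and $\mathbb E$, hence $N$. It acts on each $z^iL_a/z^{i+1}L_a$ by a scalar $c_a\in k$ independent of $i$, and the $c_a$ are not all equal.

By the Chinese remainder theorem, the projector of $L$ onto the sum of the $L_a$ with a given $c_a$ is a $z$-adic limit of elements of $k[\delta]$. It therefore preserves $N$. Repeating the argument in each summand gives $N=\bigoplus N_a$.

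*Step 3: the bound.* The operator $\partial+\partial a$ acts $R'$-linearly on the finite module $N_a/zN_a$. Choose a monic polynomial over $R'$ which kills all these operators.

The image of $N$ in $\mathbb E/\mathfrak m^n\mathbb E$ is a split $k[[z]]$-lattice. Its exponents are roots of the reduction of that polynomial modulo $\mathfrak m$. The exponents of $\Lambda_n$, viewed over $\mathbb C$, are those of $\Lambda_1$. By Lemma 3.2.2, $\Lambda_n$ lies in $z^{-c'}$ times the image of $N$, with $c'$ independent of $n$. So $\psi_n$ has a pole of order at most $c+c'$. This proves the claim.

*Step 4: algebraization.* By the claim and the theorem on formal functions, the $\psi_n$ come from a map $\psi\colon\widehat\Lambda|_U\to\mathcal O(j)^p$ over $\widehat R$.

The global sections of a vector bundle on $U\times\operatorname{Spec}\widehat R$ embed in a free $\widehat R$-module, so they are $\mathfrak m$-adically separated. Hence $\psi$ lands in $E\otimes\widehat R$ and is horizontal. On each geometric fibre over $\operatorname{Spec}\widehat R$, its determinant is either zero or nowhere zero. Its value at a point of $U(\mathbb C)$ is a unit of $\widehat R$. Thus $\psi$ is an isomorphism.

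Good lattices equipped with an isomorphism to $E$ over $U$ form a functor of $R$-algebras which commutes with filtered colimits. We have found a point of it over $\widehat R$. By Artin approximation [Art], it has a point over $R$. ∎

## 4. Asymptotic analysis with parameters

### 4.1. Moderate functions

**Recollection 4.1.1** ([Mo3, §§4.1 and 4.6]). For a complex manifold $M$, let $\mathcal A_M$ be the sheaf on $\widetilde X\times M$ of holomorphic functions on $U\times M$ with locally uniform moderate growth along $D\times M$. It is flat over $\mathcal O_{X\times M}$, and
$$R\pi_*\mathcal A_M=\mathcal O_{X\times M}(*D).$$

**Construction 4.1.2.** For a dg space $S$, embed $S^0$ locally in a manifold $M$, with ideal $J$. Put
$$\mathcal A_S=\mathcal A_M\otimes_{\mathcal O_M}\mathcal O_S,\qquad \mathcal D_S=\mathcal A_S\otimes_{\mathcal O_X}\mathcal D_X .$$
Suppose that two maps $f_1,f_2\colon M\to M'$ agree modulo $J$. By Taylor's formula with integral remainder, $f_1^*h-f_2^*h\in J\mathcal A_M$ for every $h\in\mathcal A_{M'}$. So $\mathcal A_S$ is independent of the embedding and functorial in $S$.

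For a local section $a$ of $\mathscr I$, let $\mathcal E^a=e^{-a}\mathcal A_S$, with the usual action of derivatives. This $\mathcal D_S$-module does not depend on the lift of $a$. When $a\le b$, we have a canonical map $\mathcal E^b\to\mathcal E^a$, which for $S=M$ is an inclusion of sheaves of functions. Thus $a\mapsto\mathcal E^a$ is a contravariant functor.

**Notation 4.1.3.** Fix $\theta\in\widetilde X$ and adapted coordinates, and put $t_j=\log z_j$. Given $m\in\mathbb N^q$ with $m_1>0$, put $w=z^{-m}$ and $\varphi_0=\arg w(\theta)$. For small $\varepsilon$ and small $\eta<\pi/4$, consider
$$\Sigma=\{\,|z_j|<\varepsilon,\ \ |y|<\varepsilon,\ \ |\arg w-\varphi_0|<\eta,\ \ |\arg z_j-\arg z_j(\theta)|<\eta\ \text{ for }j\ge2\,\}.$$
These sets are convex in the coordinates $(t,y)$. They are the traces on $U$ of a fundamental system of neighbourhoods of $\theta$.

Given $\varphi$ with $|\varphi-\varphi_0|<\eta$ and $\tau\ge0$, let $p_\tau$ be obtained from $p\in\Sigma$ by adding $\tau e^{i\varphi}$ to $w$, keeping $z_2,\dots,z_q,y$ fixed. Then $p_\tau\in\Sigma$, and
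$$|z_1(p_\tau)|^{-1}\le(1+\tau)\,|z_1(p)|^{-1}. \tag{4.1}$$

In the next two proofs, the point of $M$ is a holomorphic parameter and all estimates are locally uniform in it. Related statements can be found in [Sab, Chapters 8 and 12] and [Mo1, Chapter 3].

### 4.2. The Poincaré lemma

**Proposition 4.2.1.** *Let $a,b$ be sections of $\mathscr I$ on an open set $W$. For every $\mathcal O_S$-module $\mathcal N$, the natural map*
$$\mathbb C_{\{a\le b\}}\boxtimes\mathcal N\longrightarrow R\mathcal Hom_{\mathcal D_S}(\mathcal E^b,\mathcal E^a\otimes_{\mathcal O_S}\mathcal N)$$
*is an equivalence. Here $\mathbb C_{\{a\le b\}}$ is the extension by zero from the open subset of $W$ where $a\le b$.*

*Proof.* Put $f=b-a$. The target is $(\mathcal A_M\otimes\Omega_X^\bullet,\,d+df\wedge)\otimes_{\mathcal O_M}\mathcal N$. By flatness, we may assume that $S=M$ and $\mathcal N=\mathcal O_M$. We argue on a stalk over $\theta$. Either we can take $f=0$, or we can take $f=w$ after absorbing a unit into $z_1$.

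Suppose first that $f=0$ or $\cos\varphi_0>0$, so that $e^{-f}$ is moderate. Fix a base point $o$ in a convex sector $\Sigma$, and let $h$ be the usual homotopy operator given by integration along the segments $[o,p]$ in the coordinates $(t,y)$. It suffices to show that $e^{-f}he^f$ preserves moderate growth.

Along $[o,p]$ we have $|z_j|\ge\min(|z_j(o)|,|z_j(p)|)$, and the length of the segment grows logarithmically. So we only need a constant $C$ such that $\operatorname{Re}f\le\operatorname{Re}f(p)+C$ on the segment.

For $f=w$, take $\eta$ so small that $\cos\arg w$ is bounded below by a positive number on $\Sigma$. Parametrize the segment by $[0,1]$. Both $\log|w|$ and $\arg w$ are affine on it, so the derivative of $\log\operatorname{Re}w$ is at least $\log|w(p)/w(o)|-C_1$, for a constant $C_1$. If this number is non-negative, $\operatorname{Re}w$ increases along the segment. If it is negative, $|w|\le e^{C_1}|w(o)|$ on the whole segment. The required bound holds in both cases.

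Suppose now that $f=w$ and $\cos\varphi_0\le0$. Choose $\varphi$ as in Notation 4.1.3 with $\cos\varphi<0$. In the coordinates $(w,t_2,\dots,t_q,y)$, the operator $\partial_w+1$ is null-homotopic on our complex, the homotopy being contraction with $\partial_w$.

It is injective on moderate germs: a non-zero element of its kernel grows exponentially along some ray $\tau\mapsto p_\tau$, whereas by (4.1) a moderate function grows polynomially. It is also surjective, since a preimage of $g$ is
$$p\longmapsto-e^{i\varphi}\int_0^\infty\exp(\tau e^{i\varphi})\,g(p_\tau)\,d\tau,$$
which is moderate by (4.1). Hence the complex is acyclic, as required. ∎

### 4.3. Normal forms

The next proof is a variant of the exponential dichotomy method of Perron and Levinson.

**Proposition 4.3.1.** *Let $(\theta,s)\in\widetilde X\times M$ and let $Q=\operatorname{diag}(a_1,\dots,a_r)$ with $a_i\in\mathscr I_\theta$. Let $B$ be a matrix of forms whose coefficients on the $dt_j$ and $dy_j$ are bounded holomorphic functions near $(\theta,s)$. If the system*
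$$dv=(dQ+B)v$$
*is integrable, then the corresponding $\mathcal D_M$-module is isomorphic to $\bigoplus_i\mathcal E^{a_i}$ near $(\theta,s)$.*

*Proof.* We induct on the number of distinct elements of $\mathscr I_\theta$ among the $a_i$. Subtracting $a_1$ from all of them does not affect the problem.

If they are all equal, we may take $Q=0$. On a convex sector, Gronwall's inequality bounds a fundamental solution and its inverse by $Ce^{C|t|}$. Both are therefore moderate.

Otherwise, let $m$ be the largest of the pole orders of the $a_i-a_1$, and use Notation 4.1.3. Then $a_i=u_iw$ with $u_i$ holomorphic, $u_1=0$, and some $u_i(0)\neq0$. Choose $\varphi$, $\kappa$ and $\gamma>0$ so that the numbers $\operatorname{Re}(e^{i\varphi}u_i(0))$ avoid the interval $(\kappa-2\gamma,\kappa+2\gamma)$ and occur on both sides of it. Write $v=(v',v'')$, where $v'$ corresponds to the numbers below $\kappa$.

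We have $\partial_wa_i=u_i-m_1^{-1}z_1\partial u_i/\partial z_1$ and $B(\partial_w)=O(1/w)$. Along $\tau\mapsto p_\tau$, the system therefore reads
$$\dot v=(\Delta+C)v,\qquad\Delta=\operatorname{diag}(e^{i\varphi}u_i(0)),$$
where $\|C\|\le\gamma/4$ on $\Sigma$ once $\varepsilon$ is small. Let $\kappa'\in\{\kappa-\gamma,\kappa\}$. The solutions which are $O(e^{\kappa'\tau})$ are exactly the solutions with that growth of
$$v'(\tau)=e^{\Delta'\tau}v'(0)+\int_0^\tau e^{\Delta'(\tau-\sigma)}(Cv)'(\sigma)\,d\sigma,\qquad v''(\tau)=-\int_\tau^\infty e^{\Delta''(\tau-\sigma)}(Cv)''(\sigma)\,d\sigma .$$
The integral operator is a contraction for the norm $\sup e^{-\kappa'\tau}|v(\tau)|$. So each $v'(0)$ determines a unique such solution, which is the same for both values of $\kappa'$. Write $v''(0)=H(p)v'(0)$. The Neumann series converges uniformly, so $H$ is bounded and holomorphic.

We claim that the graph of $H$ is a horizontal subbundle. Let $v$ be a solution of the full system on $\Sigma$, with $v(p)$ in the graph. Then $v(p_\tau)=O(e^{(\kappa-\gamma)\tau})$.

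For $p'$ near $p$, join $p_\tau$ to $p'_\tau$ by a segment in the coordinates $(w,t_2,\dots,t_q,y)$. This segment is a translate of $[p,p']$. On it, the coefficients of $dQ+B$ are at most $C_p(1+\tau)$, with $C_p$ independent of $\tau$ and $p'$. Gronwall's inequality gives
$$|v(p'_\tau)|\le|v(p_\tau)|\exp\big(C_p(1+\tau)|p'-p|\big).$$
If $|p'-p|<\gamma/C_p$, this is $O(e^{\kappa\tau})$. Hence $v(p')$ lies in the graph, which proves the claim.

The systems induced on the graph and on the quotient have matrices
$$dQ'+B_{11}+B_{12}H\qquad\text{and}\qquad dQ''+B_{22}-HB_{12}.$$
Since $H$ is bounded, the induction hypothesis applies to both. The resulting extension of sums of modules $\mathcal E^a$ splits near $(\theta,s)$, because Proposition 4.2.1 shows that the local $\mathcal Ext^1$ vanishes. ∎

## 5. The de Rham and the Betti embeddings

### 5.1. The two functors

**Notation 5.1.1.** Let $S$ be a dg space with $S^0$ closed in an open set $M\subset\mathbb C^N$. Let $K\subset M$ be a compact polydisc. Put
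$$P=\Gamma(K,\mathcal O_M),\qquad A=\Gamma(K,\mathcal O_S).$$
The ring $P$ is Noetherian by Frisch's theorem. On $K$, the sheaf $\mathcal O_M$ is flat over $P$, and $\mathcal O_S=\mathcal O_M\otimes_PA$. Cartan's Theorem B gives $R\Gamma(K,\mathcal O_M\otimes_PV)=V$ for every $V\in\mathrm{Mod}_P$. Let $\mathfrak M(K)$ be the $\infty$-category of $\mathcal D_S$-modules on $\widetilde X\times K$.

We view objects of $\mathrm{DMod}(A)$ as $\mathcal D_X(*D)\otimes A$-modules, and we define
$$\Phi\colon\mathrm{DMod}(A)\to\mathfrak M(K),\qquad\Phi(E)=\mathcal A_S\otimes_{\mathcal O_X(*D)\otimes A}E .$$

**Proposition 5.1.2.** *The functor $\Phi$ is $A$-linear, $t$-exact and fully faithful, and it preserves colimits.*

*Proof.* On underlying objects, $\Phi(E)=\mathcal A_M\otimes_{\mathcal O_X(*D)\otimes P}E$. So $t$-exactness follows from Recollection 4.1.1 and the flatness of analytification.

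The source is generated by the modules $\mathcal D_U\otimes\mathcal O(j)\otimes A$. For full faithfulness, it thus suffices to show that
$$R\Gamma(U,G)\to R\Gamma(\widetilde X\times K,\mathcal A_M\otimes G)$$
is an equivalence for every quasi-coherent $\mathcal O_U\otimes P$-module $G$. Both sides commute with colimits, since $\widetilde X\times K$ is compact and finite dimensional. So we may take $G=\mathcal O(j)\otimes P$. By Recollection 4.1.1, GAGA and the Künneth formula, the right hand side is then
$$\operatorname*{colim}_cR\Gamma(X^{\mathrm{an}}\times K,\mathcal O(j)(cD))=R\Gamma(U,\mathcal O(j))\otimes P .\qquad∎$$

For a small open set $W$, consider the colimit preserving functor
$$F\longmapsto\int^{a\in\mathscr I(W)}\mathcal E^a\otimes_AF(a)$$
from $\mathrm{Fun}(\mathscr I(W),\mathrm{Mod}_A)$ to $\mathcal D_S$-modules on $W\times K$. It sends $h_a\otimes V$ to $\mathcal E^a\otimes_AV$. It takes left Kan extension along $\mathscr I(W)\to\mathscr I(W')$ to restriction. Since small open sets form a basis, these functors glue to
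$$\Theta\colon\mathrm{St}(A)\to\mathfrak M(K).$$

**Proposition 5.1.3.** *The functor $\Theta$ is $A$-linear, $t$-exact and fully faithful, and it preserves colimits. Its image consists of the modules which are, locally on $\widetilde X$, of the form $\bigoplus_a\mathcal E^a\otimes_AV_a$.*

*Proof.* Colimits in $\mathrm{St}(A)$ are computed objectwise by Recollection 2.3.1(1), so $\Theta$ preserves them. It is $t$-exact by flatness.

Let $W$ be small, with initial point $\theta$. By Proposition 4.2.1, the direct image on $W$ of $R\mathcal Hom(\mathcal E^b,\mathcal E^a\otimes_AV)$ is the constructible sheaf $\mathbb C_{\{a\le b\}}\otimes V$. Its sections over $W$ are its stalk at $\theta$, namely $(h_a\otimes V)(b)$. It follows that
$$R\operatorname{Hom}(\mathcal E^b\otimes_AV',\mathcal E^a\otimes_AV)=R\operatorname{Hom}(h_b\otimes V',h_a\otimes V).$$
So $\Theta$ is fully faithful over every small open set. Both remaining assertions follow by descent. ∎

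We say that $E$ and $F$ are *associated* if $\Phi(E)\simeq\Theta(F)$. Each then determines the other. The relation is compatible with cones, cohomology objects and base change. In particular, the objects on either side which have an associate are closed under cones and extensions.

The same formulas make sense over Stein open sets and are natural in $S$. Open neighbourhoods of a point and compact polydiscs around it are mutually cofinal. The two propositions therefore exhibit $\mathbf{Conn}^{\mathrm{an}}$ and $\mathbf{St}_{\mathscr I}^{\mathrm{an}}$ as **full subfunctors** of the functor sending $S$ to the $\infty$-groupoid of $\mathcal D_S$-modules.

**Corollary 5.1.4.**

1. *Over a manifold, a family of flat bundles of type $\mathscr I$ is associated with a family of Stokes filtered local systems.*
2. *Over a point, association is the equivalence of Recollection 2.2.2(2). Every flat bundle with a good lattice is of type $\mathscr I$.*

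*Proof.* Suppose that $E$ has a good lattice over $\mathcal O_{M,s}$. By Proposition 4.3.1, $\Phi(E)$ is a finite sum of modules $\mathcal E^a$ near each $(\theta,s)$. Since $\widetilde X$ is compact, Proposition 5.1.3 gives $\Phi(E)\simeq\Theta(F)$ over some $K$ around $s$. Together with Theorem 3.3.1, this proves (1).

Over a point, $F(a)=\operatorname{Hom}(\mathcal E^a,\Phi(E))$ is the space of horizontal sections $v$ such that $e^{-a}v$ is moderate. This identifies association with the classical functor. Finally, if $E$ has a good lattice, its associate is also associated with a bundle of type $\mathscr I$. That bundle is $E$ by Proposition 5.1.2. ∎

### 5.2. Two permanence properties

An object of $\mathrm{DMod}(P)$ is *bounded coherent* if it is so over $\mathcal O_U\otimes P$. An object of $\mathrm{St}(P)$ is bounded coherent if its values are. We say *coherent* when the object is moreover concentrated in degree $0$.

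The first lemma disposes of derived structures.

**Lemma 5.2.1.** *Put $A_0=H^0(A)$.*

1. *Let $E\in\mathbf{Conn}(A)$. If $E\otimes_AA_0$, viewed over $P$, has a bounded coherent associate, then $E$ has an associate in $\mathbf{St}_{\mathscr I}(A)$.*
2. *The same holds with the roles of $\mathbf{Conn}$ and $\mathbf{St}_{\mathscr I}$ exchanged.*

*Associated objects have the same Tor-amplitude over $A$.*

*Proof.* We prove (1). Put $E_0=E\otimes_AA_0$ and let $F_0$ be its associate over $P$. By full faithfulness and Lemma 2.3.2, $F_0$ inherits an $A_0$-module structure, and it is associated with $E_0$ over $A_0$. Hence $E_0\otimes_{A_0}N$ is associated with $F_0\otimes_{A_0}N$ for every $A_0$-module $N$.

Taking $N=H^{-n}(A)$ and forming extensions, we find associates $F_n\in\mathrm{St}(A)$ of the objects $E\otimes_A\tau_{\ge-n}A$. Since $E$ is bounded above, the tower $(F_n)$ stabilizes in every range of degrees bounded below. Its limit $F$ is a Stokes functor by Recollection 2.3.1(1). By $t$-exactness, and because $\widetilde X\times K$ is finite dimensional, both $\Theta(F)$ and $\Phi(E)$ are the limit of the $\Theta(F_n)$. So $E$ and $F$ are associated, and $F\otimes_AA_0\simeq F_0$.

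For discrete $N$, the objects $E_0\otimes_{A_0}N$ and $F_0\otimes_{A_0}N$ have cohomology in the same degrees. This gives the assertion on Tor-amplitude. The values of $F_0$ are thus bounded coherent and of finite Tor-amplitude, hence perfect. A module which is bounded above is perfect as soon as its base change to $H^0$ is. So the values of $F$ are perfect.

The proof of (2) is the same, with the limit taken in $\mathrm{DMod}(A)$. In the last step one uses that $U$ is smooth: a bounded coherent complex on $U\times\operatorname{Spec}A_0$ of finite Tor-amplitude over $A_0$ is perfect. ∎

The second lemma allows us to modify the base.

**Lemma 5.2.2.** *Let $b\colon Y\to\operatorname{Spec}P$ be projective, and put $Z=b^{-1}(K)\subset Y^{\mathrm{an}}$. Let $G$ be a coherent sheaf with flat connection on $U\times Y$. Let $F$ be an analytic family of Stokes filtered local systems near $Z$. Suppose that $\Phi(G)\simeq\Theta(F)$ on $\widetilde X\times Z$.*

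*Then, after shrinking $K$ around a given point, $R\Gamma(Z,F)$ is a bounded coherent Stokes functor over $P$, and it is associated with $Rb_*G$.*

*Proof.* Compute $R\Gamma(Z,F)$ objectwise from a finite cover of $Z$ by small Stein compact sets. This expresses it as a finite limit of Stokes functors over $P$. It is therefore Stokes by Recollection 2.3.1(1). It is bounded coherent by Grauert's theorem.

For every coherent sheaf $\mathcal N$ near $Z$, the natural map
$$\mathcal A_M\otimes_PR\Gamma(Z,\mathcal N)\longrightarrow Rb_*(\mathcal A_{Y^{\mathrm{an}}}\otimes\mathcal N) \tag{5.1}$$
is an equivalence; compare [Mo3, §4.4]. To see this, embed $Y$ in a projective space and resolve $\mathcal N$. We are reduced to $\mathcal N=\mathcal O(n)$ on $\mathbb P^c\times M$.

Resolve $\mathcal A_{\mathbb P^c\times M}\otimes\mathcal O(n)$ by the Dolbeault complex along $\mathbb P^c$. Its coefficients are smooth along $\mathbb P^c$, holomorphic in the other variables, and moderate with all their derivatives. Its terms are acyclic for $b_*$. The Green operator of $\mathbb P^c$ is continuous on smooth forms, so it preserves these conditions. It contracts the direct image onto $\mathcal A_M\otimes H^\bullet(\mathbb P^c,\mathcal O(n))$. This proves (5.1).

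Now consider the natural maps
$$\Phi(Rb_*G)\longrightarrow Rb_*\Phi(G)\simeq Rb_*\Theta(F)\longleftarrow\Theta(R\Gamma(Z,F)).$$
For the first, we may forget the connection. Both sides commute with colimits in $G$, so we are reduced to $G=\mathcal O(j)\boxtimes\mathcal O(n)$, and (5.1) applies.

For the second, we work over a small open set $W$. The poset $\mathscr I(W)$ is finite, so $F$ is a finite iterated extension of functors $h_a\otimes\mathcal N_a$, where the $\mathcal N_a$ are vector bundles near $Z$. Again (5.1) applies. ∎

## 6. The Riemann–Hilbert correspondence

In §§6.1 and 6.3 we fix $s\in M$ and shrink $K$ around $s$ freely. The schemes, coherent objects and maps that we construct are finitely presented. We may therefore construct them over $P=\mathcal O_{M,s}$ and spread them out to some $K$.

### 6.1. From flat bundles to Stokes functors

Call a coherent object $G\in\mathrm{DMod}(P)$ *admissible* if its underived fibres $G/\mathfrak m_{s'}G$ are of type $\mathscr I$ for all $s'$ near $s$.

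**Lemma 6.1.1.**

1. *Admissible objects are closed under subquotients and extensions.*
2. *If the derived fibres of a bounded coherent object have cohomology of type $\mathscr I$, then its cohomology objects are admissible.*
3. *A coherent object with a coherent associate is admissible.*

*Proof.* (1) Quotients and extensions are clear. Let $G'\subset G$ with $G$ admissible. By the Artin–Rees lemma, $G'/\mathfrak m_{s'}G'$ is a subquotient of $G/\mathfrak m_{s'}^nG$ for some $n$. The latter is an iterated extension of quotients of sums of copies of $G/\mathfrak m_{s'}G$.

(2) The top cohomology object is admissible. By (1) and the Koszul complex, the derived fibres of an admissible object have cohomology of type $\mathscr I$. We conclude by descending induction on the degree.

(3) Restrict to a point, take $H^0$, and apply Corollary 5.1.4(2). ∎

**Proposition 6.1.2.** *Every admissible object has a coherent associate.*

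*Proof.* We use Noetherian induction on the annihilator $J\subset P$ of the admissible object $G$. We may assume that $G\ne0$.

If $J$ is not prime, choose $f,g\notin J$ with $fg\in J$. Then $fG$ and $G/fG$ are admissible and have strictly larger annihilators. Their extension $G$ therefore has a coherent associate.

Suppose that $J$ is prime. By flattening [RG] and resolution of singularities, there is a projective birational map $b\colon Y\to\operatorname{Spec}(P/J)$, with $Y$ regular, such that the strict transform $G'$ of $G$ is flat over $Y$. Here $G'$ is the underived pullback modulo its $\mathcal O_Y$-torsion, so it inherits a connection.

Its fibres over $Y$ are coherent sheaves with connection, hence locally free. So $G'$ is a vector bundle. Its fibres at points of the manifold $Y^{\mathrm{an}}$ are quotients of fibres of $G$, and are therefore of type $\mathscr I$.

By Corollary 5.1.4(1), $G'$ is associated with an analytic family of Stokes filtered local systems on $Y^{\mathrm{an}}$. By Lemma 5.2.2, $Rb_*G'$ has a bounded coherent associate. Its cohomology objects are thus admissible.

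The map $G\to Rb_*G'$ is an equivalence at the generic point of $\operatorname{Spec}(P/J)$. The cohomology objects of its cone are admissible and have annihilators strictly containing $J$. By induction, the cone has a bounded coherent associate. Hence so does $G$, and this associate lies in degree $0$ by $t$-exactness. ∎

**Corollary 6.1.3.** *Association defines a fully faithful morphism*
$$\mathrm{RH}\colon\mathbf{Conn}^{\mathrm{an}}_{\mathscr I}\to\mathbf{St}^{\mathrm{an}}_{\mathscr I}$$
*which preserves Tor-amplitude.*

*Proof.* Both sides are full subfunctors of the functor of $\mathcal D_S$-modules. So it suffices to find an associate of a given family $E$ locally on $S$. Use Notation 5.1.1 and put $E_0=E\otimes_AA_0$.

The derived fibre of $E_0$ over $P$ at $s'$ is $E_0\otimes_{A_0}(A_0\otimes_P\mathbb C_{s'})$. It vanishes if $s'\notin t_0S$. Otherwise it is a finite iterated extension of shifts of $E_{s'}$. By Lemma 6.1.1(2) and Proposition 6.1.2, $E_0$ has a bounded coherent associate over $P$. Now apply Lemma 5.2.1(1). ∎

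### 6.2. Uniformization by lattices

Write $\mathbf S$ for the classical truncation of $\mathbf{St}^{\mathrm{flat}}_{\mathscr I}$.

**Construction 6.2.1.** Fix a point $x_\nu$ of $D_\nu$ lying on no other component of $D$. On the circle $\pi^{-1}(x_\nu)$, the total graded object of a Stokes filtered local system is a local system [PT, §5.3]. Its monodromy is the *formal monodromy* $T_\nu$. The coefficients of its characteristic polynomial are regular functions on $\mathbf S$, defined over $\mathbb Z$.

Let $\Lambda$ be a good lattice over $\mathbb C$, and restrict it to a disc transverse to $D_\nu$ in a chart of $\mathcal X$. Its formal solutions have leading terms $e^az^{-\lambda}$, up to logarithms, where $\lambda$ runs through the exponents. So the eigenvalues of $T_\nu^d$ on $\mathrm{RH}(\Lambda|_U)$ are the numbers $\mathbf e(\lambda)$, counted with multiplicity.

For a window $\Xi$, let $\mathbf S^{\mathrm{an}}_\Xi$ be the open substack where the eigenvalues of each $T_\nu^d$ lie in $\mathbf e(\Xi_\nu)$. These substacks cover $\mathbf S^{\mathrm{an}}$.

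**Theorem 6.2.2.** *For every window $\Xi$, the map $\Lambda\mapsto\mathrm{RH}(\Lambda|_U)$ is an isomorphism of analytic stacks*
$$\mathbf{Lat}^{\mathrm{an}}_{\mathscr I,\Xi}\xrightarrow{\ \sim\ }\mathbf S^{\mathrm{an}}_\Xi .$$

*Proof.* The map is defined by Corollaries 5.1.4(2) and 6.1.3. We first show that it is an equivalence on points with values in a local Artinian algebra $A$. It is fully faithful there by Proposition 3.2.3(1) and Corollary 6.1.3.

Let $F\in\mathbf S^{\mathrm{an}}_\Xi(A)$. Viewed over $\mathbb C$, it is associated with a flat bundle $E$ of type $\mathscr I$. By full faithfulness, $A$ acts on $E$. By $t$-exactness, $E$ is flat over $A$. Proposition 3.2.3(2) now provides a lattice with exponents in $\Xi$.

Both stacks have affine diagonal. For $\mathbf S$, this is because a morphism is determined, on a finite cover by small open sets, by finitely many matrices subject to linear equations. Given two families of lattices, the induced map between spaces of isomorphisms is thus a map of complex spaces. It is bijective on Artinian points, so it is an isomorphism. Hence our morphism is a monomorphism.

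Finally, take smooth atlases $T$ of the source and $T'$ of the target. The projection $T\times_{\mathbf S^{\mathrm{an}}}T'\to T'$ is a surjective map of complex spaces with the infinitesimal lifting property. It is therefore smooth and has local sections. So our morphism is also an epimorphism. ∎

Together with Proposition 3.1.2, this proves Theorem 1.3.

### 6.3. From Stokes functors to flat bundles

**Proposition 6.3.1.** *Every coherent object $F\in\mathrm{St}(P)$ has a coherent associate.*

*Proof.* We again induct on the annihilator $J$. The functors $fF$ and $F/fF$ are Stokes for $f\in P$, by the proof of Lemma 2.3.2. As in Proposition 6.1.2, we may therefore assume that $J$ is prime.

Locally on $\widetilde X$, write $F=\bigoplus h_a\otimes V_a$. The module $\bigoplus V_a$ is a stalk of the underlying local system, so its isomorphism class does not depend on the point. Choose a projective birational map $b\colon Y\to\operatorname{Spec}(P/J)$ for which the strict transform of this module is locally free. The same then holds for each summand $V_a$. So the objectwise strict transform $F'$ of $F$ is a family of Stokes filtered local systems over $Y$.

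At a point of $b^{-1}(s)$, the graded object of $F'$ is a quotient of that of $F/\mathfrak m_sF$. The eigenvalues of the formal monodromy along $b^{-1}(s)$ thus lie in a finite set. Since $b$ is proper, we can shrink $K$ and choose a single window $\Xi$ such that $F'$ maps a neighbourhood of $Z=b^{-1}(K)$ to $\mathbf S^{\mathrm{an}}_\Xi$.

By Theorem 6.2.2, $F'$ comes from an analytic good lattice on $\mathcal X^{\mathrm{an}}\times Z$. Its direct image on $X^{\mathrm{an}}\times Z$ is coherent, and its connection has poles of bounded order. By relative GAGA, both the sheaf and the connection are algebraic on $X\times Y$. Restricting to $U\times Y$, we obtain a coherent sheaf with flat connection associated with $F'$.

Lemma 5.2.2 shows that $Rb_*F'=R\Gamma(Z,F')$ has a bounded coherent associate. The cone of $F\to Rb_*F'$ is a bounded coherent Stokes functor whose cohomology objects have annihilators strictly containing $J$. We conclude by induction. ∎

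We can now prove the main theorem.

**Theorem 6.3.2.** *The morphism $\mathrm{RH}\colon\mathbf{Conn}^{\mathrm{an}}_{\mathscr I}\to\mathbf{St}^{\mathrm{an}}_{\mathscr I}$ is an equivalence. It identifies families of flat bundles with $(\mathbf{St}^{\mathrm{flat}}_{\mathscr I})^{\mathrm{an}}$, and on points it is the classical correspondence.*

*Proof.* By Corollary 6.1.3, it remains to lift a given $F\in\mathbf{St}_{\mathscr I}(A)$ locally on $S$. The functor $F\otimes_AA_0$ is bounded coherent over $P$. Applying Proposition 6.3.1 to its cohomology objects, we see that it has a bounded coherent associate.

By Lemma 5.2.1(2), $F$ is associated with some $E\in\mathbf{Conn}(A)$. The cohomology bundles of the fibres of $E$ are of type $\mathscr I$, by base change and Corollary 5.1.4(2). So $\mathrm{RH}$ is an equivalence. In particular its source inverts quasi-isomorphisms, since its target does.

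An object of $\mathbf{Conn}(A)$ has Tor-amplitude $[0,0]$ over $A$ exactly when it is a vector bundle, because coherent sheaves with connection on $U$ are locally free. This gives the second assertion. The third is Corollary 5.1.4(2). ∎

## 7. Formal monodromy

### 7.1. Exponents and eigenvalues

Fix a rank $r$, and put $\mathfrak t=\mathbb C^{rl}$ and $\mathbb T=(\mathbb C^\times)^{rl}$. We apply $\mathbf e$ coordinatewise.

**Construction 7.1.1.** Let $\mathbf S'$ parametrize Stokes filtered local systems of rank $r$ together with an ordering of the eigenvalues of each $T_\nu^d$. Let $\mathbf{Lat}'$ parametrize good lattices of rank $r$ together with an ordering of the exponents along each $D_\nu$. These are finite flat covers of the rank $r$ parts of $\mathbf S$ and $\mathbf{Lat}_{\mathscr I}$. We replace both by their reductions. They carry algebraic maps
$$\mu\colon\mathbf S'\to\mathbb T,\qquad\lambda\colon\mathbf{Lat}'\to\mathfrak t .$$

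Call a point of $\mathbf{Lat}'$ *non-resonant* if no two exponents along the same $D_\nu$ differ by a non-zero integer. This means that its exponents lie in some window. Theorem 6.2.2 and Construction 6.2.1 have the following consequence.

> $(\ast)$ Every point of $\mathbf S'$ is the image of a non-resonant point of $\mathbf{Lat}'$. At every non-resonant point, $\mathrm{RH}$ induces an isomorphism of analytic germs, under which $\mu=\mathbf e\circ\lambda$.

### 7.2. Density of quasi-unipotent Stokes data

**Theorem 7.2.1.** *Let $Z$ be an irreducible component of $\mathbf S$ over $\mathbb C$, of rank $r$. The Zariski closure in $\mathbb T$ of the tuples of eigenvalues of $(T_1,\dots,T_l)$ on $Z$ is a finite union of torsion translates of subtori. The points of $Z$ where all the $T_\nu$ are quasi-unipotent are Zariski dense.*

*Proof.* The $d$-th power map of $\mathbb T$ is finite, and the components of the preimage of a torsion translate of a subtorus are of the same kind. We may therefore replace $T_\nu$ by $T_\nu^d$.

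Let $Z'$ be an irreducible component of $\mathbf S'$, and let $B$ be the closure of $\mu(Z')$. We show that $B$ is a torsion translate of a subtorus.

Choose a smooth point of $\mathbf S'$ lying on $Z'$, and a non-resonant point $y\in\mathbf{Lat}'$ above it. By $(\ast)$, $y$ is smooth, so it lies on a unique component $Y'$. Let $C\subset\mathfrak t$ be the closure of $\lambda(Y')$.

The maps $\lambda$ and $\mu$ have the same generic rank on the common germ. Hence $\dim C=\dim B$. Moreover $\mathbf e(C)\subset B$, by analytic continuation. By Ax's theorem [Ax], the Zariski closure of the exponential of an irreducible algebraic subvariety of $\mathfrak t$ is a translate of a subtorus. So $B$ is a translate of a subtorus $\mathbb T_0$.

Let $\chi$ be a character of $\mathbb T$ which is trivial on $\mathbb T_0$. Write $\chi\circ\mathbf e=\mathbf e\circ\ell$, with $\ell$ an integral linear form. Then $\ell$ takes a constant value $c$ on $C$, and $\chi$ takes the value $\mathbf e(c)$ on $B$. We claim that $c$ is rational.

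Let $\sigma\in\operatorname{Aut}(\mathbb C)$. By Lemma 2.1.2, the conjugate triple $(X,D,\mathscr I)^\sigma$ makes sense, and it is again as in Situation 1.1. Its stack $\mathbf{Lat}'$ is the conjugate of ours. It has the component $Y'^\sigma$, on which $\ell\circ\lambda=\sigma(c)$. The point $y^\sigma$ is smooth and non-resonant.

Apply $(\ast)$ to the conjugate triple. We obtain an irreducible component of its stack $\mathbf S'$ on which $\chi\circ\mu$ is the constant $\mathbf e(\sigma(c))$. That stack, its components and the map $\mu$ are defined over $\overline{\mathbb Q}$. Hence
$$\mathbf e(\sigma(c))\in\overline{\mathbb Q}\qquad\text{for every }\sigma\in\operatorname{Aut}(\mathbb C).$$
So $c$ has countably many conjugates, and is therefore algebraic. Since $\mathbf e(c)$ is algebraic too, the Gelfond–Schneider theorem gives $c\in\mathbb Q$.

Every character trivial on $\mathbb T_0$ thus takes a root of unity as its value on $B$. This means that $B$ is a torsion translate of $\mathbb T_0$. Finitely many components $Z'$ lie over $Z$, so the first assertion follows.

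The image under $\mu$ of a non-empty open substack of $Z'$ contains a non-empty open subset of $B$. It therefore contains a torsion point. So the quasi-unipotent points are dense in each $Z'$, and hence in $Z$. ∎
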